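\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\tC}{\widetilde{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ram}{\mathrm{Ram}}
\DeclareMathOperator{\rk}{rk}

\title{The normal bundle of pentagonal canonical curves}
\author{Claude}
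\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine which pentagonal canonical curves of genus $g\geq 202$ have stable normal bundle. Stability fails exactly when the curve is birational to a $5$-section of a Hirzebruch surface of arithmetic genus at most $(4g+10)/3$, and then the bundle is not semistable. In genus $8$ this condition amounts to the existence of a $\mathfrak g^2_7$, so the result carries a theorem of G.~Bruns over to all large genera.
\end{abstract}

\section{Introduction}

Let $C\subseteq\PP^{g-1}$ be a smooth complex canonical curve. Its normal bundle $\cN_C$ has rank $g-2$ and slope $2g+4+6/(g-2)$. Aprodu, Farkas and Ortega \cite{AFO} showed that $\cN_C$ is unstable for tetragonal curves of genus at least $6$, and stable for genus $7$ curves of gonality $5$. They conjectured stability for the general curve of every genus $g\geq7$, and asked whether their description of the unstable locus has an analogue in higher genus.

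For the general curve, Coskun, Larson and Vogt \cite{CLV22} proved semistability for $g\geq7$, and hence stability for $g\equiv1,3\pmod 6$. The description of the unstable locus is among the problems of their survey \cite{CLV26}. Fontana \cite{Fon1,Fon2} computed the Harder--Narasimhan filtration for general trigonal and tetragonal curves. The first gonality in which stability can occur is $5$, and here Bruns \cite{Bruns} settled genus $8$: a pentagonal curve of genus $8$ has stable normal bundle if and only if it has no $\mathfrak g^2_7$.

In this paper we find the condition that replaces the $\mathfrak g^2_7$ in higher genus.

\begin{definition}
Let $C$ be a curve of genus $g$ and gonality $5$. A \emph{model} of $C$ is an integral curve $C'$ with normalization $C$ that lies on a Hirzebruch surface and has degree $5$ on the fibres of the ruling. The \emph{defect} $\delta(C)$ is the minimum of $p_a(C')-g$ over all models.
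\end{definition}

\begin{theorem}\label{thm:main}
Let $C$ be a canonical curve of gonality $5$ and genus $g\geq202$. Then $\cN_C$ is stable if and only if
\[ 3\,\delta(C)>g+10. \]
If this inequality fails, then $\cN_C$ is not semistable.
\end{theorem}

The theorem makes no generality assumption on $C$, or on the ramification or monodromy of its pencil. For $g=7$ and $g=8$ the same inequality gives exactly the criteria of \cite{AFO} and \cite{Bruns}; see Remark~\ref{rem:low}.

\begin{corollary}\label{cor:main}
Let $g\geq202$. The pentagonal curves whose normal bundle is not stable form a nonempty subset of codimension at least $(g-5)/3$ in the pentagonal locus. The general curve of each gonality $k\geq5$ has stable normal bundle.
\end{corollary}

Here is an outline of the proof. A pentagonal curve lies on a fourfold scroll. This presents its conormal bundle as an extension of a rank $3$ bundle by a twisted kernel bundle, generalizing the sequence on which the argument of \cite{Bruns} rests. We study a subbundle by comparing its five conjugates on the Galois closure of the pencil. They collide at the ramification points, which yields inequalities of Vandermonde type. In Section~\ref{sec:scroll} we bound the subbundles of the rank $3$ quotient, and the number $(g+10)/3$ appears there. In Section~\ref{sec:lift} we estimate how many sections are needed to lift such a subbundle. This leaves one kind of subbundle of the kernel bundle, which we describe in Section~\ref{sec:kernel} and exclude in Section~\ref{sec:stable}. Curves of small defect are treated in Section~\ref{sec:small}.

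The scroll and its relative quadrics are those of Schreyer \cite{Schreyer} and Casnati--Ekedahl \cite{CE}. Their description on the Galois closure is in the spirit of \cite{CVZ}.

\begin{remark}
The instability half of Theorem~\ref{thm:main} is proved for all $g\geq9$. We do not prove the stability half for $9\leq g\leq201$. The bound $202$ comes from our estimates, and we know of no exception below it.
\end{remark}

\section{Stability of the normal bundle for curves of large defect}

Let $C'\subseteq\PP(\cU)$ be a model, where $\cU$ is a rank $2$ bundle on $\PP^1$, and let $H$ be the tautological class, so that $H^2=\deg\cU$. Adjunction gives
\begin{equation}\label{eq:model}
p_a(C')=4\,H\cdot C'-10\deg\cU-4,\qquad -K_{\PP(\cU)}\cdot C'=\tfrac12\,(p_a(C')+24).
\end{equation}
In particular $\delta(C)\equiv g\pmod2$.

Throughout this section $C$ is pentagonal, $g\geq202$ and $3\delta(C)>g+10$. We put
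\[ n=g-1>200,\qquad e=\frac{n+5}{2},\qquad c=\frac{3n+65}{10}. \]
By parity, $3\delta(C)\geq n+13$.

\subsection{Description of the conormal bundle}

Let $\pi\colon C\to\PP^1$ have degree $5$, with ramification divisor $\Ram$ of degree $4e$. Write
\[ K=\omega_C,\quad A=\pi^*\OO(1),\quad L=K\otimes A^{-1},\quad \omega_\pi=K\otimes A^2,\quad V=H^0(K),\quad V_1=H^0(L). \]
A line bundle $D$ on $C$ satisfies $\deg\pi_*D=\deg D-2e$. The bundle $L$ is globally generated, since a base point would give a plane sextic model. Its kernel bundle $M_L=\ker(V_1\otimes\OO_C\to L)$ has rank $n-4$ and degree $5-2n$.

The kernel $\cE$ of the trace $\pi_*K\to\OO(-2)$ has rank $4$ and degree $n-3$. As $H^1(\cE(-1))=0$, it has the standard resolution
\begin{equation}\label{eq:res}
0\to V_1\otimes\OO(-1)\to V\otimes\OO\to\cE\to0,
\end{equation}
whose connecting map identifies $H^0(\cE(-1))$ with $V_1$. The curve $C$ embeds in $X=\PP(\cE)$. Put
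\[ \cR=\cN_C^\vee\otimes K,\qquad \cR_X=\cN_{C/X}^\vee\otimes K,\qquad M=\ker(\pi^*\cE\to K). \]
The bundle $\cR\subseteq V\otimes\OO_C$ has fibre $H^0(K(-2p))$ at $p$, rank $n-1$ and degree $-6n$. We have $\deg M=3n-15$, and the relative conormal sequence reads
\begin{equation}\label{eq:conormal}
0\to\cR_X\to M\to K\otimes\Omega_{C/\PP^1}\to0.
\end{equation}
The last map differentiates a section at the point where it vanishes. Thus $\cR_X$ has rank $3$ and degree $n-25$.

The pullback of \eqref{eq:res} maps $\cR$ into $\cR_X$ with kernel $M_L\otimes A^{-1}$. Comparing ranks and degrees, we obtain the exact sequence
\begin{equation}\label{eq:fund}
0\to M_L\otimes A^{-1}\to\cR\to\cR_X\to0.
\end{equation}

\subsection{Conjugate subsheaves}

Let $\tC\to\PP^1$ be the Galois closure of $\pi$, with its five maps $p_1,\dots,p_5\colon\tC\to C$. We divide all degrees on $\tC$ by $\deg p_a$. Pullback from $C$ then preserves degrees, as well as maximal and minimal slopes, while pullback from $\PP^1$ multiplies degrees by $5$. A bundle on $\PP^1$ and its pullback to $\tC$ are denoted by the same letter.

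Let $\Gamma_a\subseteq C\times\tC$ be the graph of $p_a$, so that $C\times_{\PP^1}\tC=\sum\Gamma_a$. Regard $\Delta_{ab}=\Gamma_a\cap\Gamma_b$ as a divisor on $\tC$. Then $\sum_{b\neq a}\Delta_{ab}=p_a^*\Ram$, and
\[ \deg\Delta_{ab}=e\qquad\text{for all }a\neq b. \]
This is clear if the Galois group is transitive on pairs. Otherwise the group is cyclic or dihedral, and its two orbits are the sides and the diagonals of a pentagon. Where the inertia is a rotation, all ten pairs of graphs meet simply. Where it is a reflection, one side and one diagonal do. So both orbits contribute equally.

Let $\cW$ be a vector bundle on $\PP^1$ and $G\subseteq\pi^*\cW$ a subsheaf. Its \emph{conjugates} are the sheaves $G^a=p_a^*G\subseteq\cW$. The saturations of their sum and of their intersection descend to subbundles of $\cW$, which we call the \emph{span} and the \emph{core} of $G$.

Since $5$ is prime, the generic fibres of the $G^a$ are all equal or all distinct. If any two of them meet in codimension one, then by linear algebra the span has rank $\rk G+1$ or the core has rank $\rk G-1$.

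\begin{lemma}\label{lem:collide}
Number the conjugates in any order. Let $S_k$ be the saturation of $G^1+\dots+G^k$, and let $J$ be the image of $G^{k+1}$ in $\cW/S_k$. Then
\[ \deg S_{k+1}\geq\deg S_k+\deg J+ke\rk J. \]
If $G$ is a subbundle, the map $G^1\cap\dots\cap G^k\to\cW/G^{k+1}$ vanishes on $\sum_{a\leq k}\Delta_{a,k+1}$, a divisor of degree $ke$.
\end{lemma}

\begin{proof}
On $\sum\Gamma_a$ there is a map of vector bundles from the pullback of $G$ to the pullback of $\cW/S_k$, and it vanishes on $\Gamma_1,\dots,\Gamma_k$. Lift its local entries to the smooth surface $C\times\tC$. The lifts are divisible by the equation of $\Gamma_1+\dots+\Gamma_k$. Restricting to $\Gamma_{k+1}$, we see that $G^{k+1}\to\cW/S_k$ vanishes on $\sum_{a\leq k}\Delta_{a,k+1}$. This gives the inequality. For the second claim, apply the same argument to the map from the pullback of $G^1\cap\dots\cap G^k$ to that of $\pi^*\cW/G$.
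\end{proof}

The hypothesis on the defect enters only through the next lemma. Put
\[ \tau_0=\tau_1=0,\qquad\tau_2=\frac{2n+14}3,\qquad\tau_3=\frac{5n+29}3,\qquad\tau_4=6e,\qquad\tau_5=10e, \]
and note that $\tau_f\geq\binom f2e$.

\begin{lemma}\label{lem:line}
Let $\cU$ be a vector bundle of rank $f$ on $\PP^1$ and $D$ a line bundle on $C$.
\begin{enumerate}
\item[(i)] If $\cU\subseteq\pi_*D$, then $5\deg\cU\leq f\deg D-\tau_f$.
\item[(ii)] If $D\subseteq\pi^*\cU$ has span $\cU$, then $5\deg\cU\geq f\deg D+\tau_f$.
\item[(iii)] If $P\subseteq\pi^*\cU$ has rank $f-1$ and zero core, then $5(f-1)\deg\cU\geq f\deg P+\tau_f$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) is clear for $f\leq1$. For $f=2$ we may assume that $\cU$ generates $D$. The image of $C\to\PP(\cU)$ is not a section, so it is a model. Write its arithmetic genus as $g+\delta'$. By \eqref{eq:model},
\begin{equation}\label{eq:ranktwo}
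5\deg\cU=2\deg D-e-\delta'/2,
\end{equation}
and $\delta'\geq(n+13)/3$ gives the claim. For $f\geq3$, the annihilator of $\cU$ in $(\pi_*D)^\vee=\pi_*(\omega_\pi\otimes D^{-1})$ has rank $5-f$ and degree at least $\deg\cU-\deg D+2e$. Apply the cases already proved to it, and use $\tau_f=\tau_{5-f}+(4f-10)e$.

For (ii), apply (i) to $\cU^\vee\subseteq\pi_*D^{-1}$. For (iii), apply (i) with $D$ the torsion-free quotient of $\pi^*\cU/P$.
\end{proof}

We will also need coordinates. The bundle $\cE(2)\subseteq(\pi_*\OO_C)^\vee$ consists of the functionals that kill $1$. At the generic point of $\tC$, the basis $p_1^*,\dots,p_5^*$ therefore identifies $\cE$ with the space of vectors $(\ell_1,\dots,\ell_5)$ of sum zero. Here $\cR_X^a$ is given by $\ell_a=0$. In particular, every subsheaf of $M$ has zero core.

The section $E_{ij}=p_i^*-p_j^*$ of $\cE(2)$ vanishes on $\Delta_{ij}$. For $a\neq i,j$ it defines a map
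\begin{equation}\label{eq:Eij}
\OO(-2)\otimes\OO_{\tC}(\Delta_{ij}-\Delta_{ai}-\Delta_{aj})\to\cR_X^a.
\end{equation}
Indeed, divide $E_{ij}$ by a local equation of $\Delta_{ij}$ and lift it to $V\otimes\OO_{\tC}$. The result is a section of $K$ on $C\times\tC$, locally over $\tC$, which vanishes on the three graphs other than $\Gamma_i,\Gamma_j$. Its derivative on $\Gamma_a$ thus vanishes on $p_a^*\Ram-\Delta_{ai}-\Delta_{aj}$. Now use \eqref{eq:conormal}.

\subsection{The conormal bundle in the scroll}\label{sec:scroll}

\begin{proposition}\label{prop:scroll}
Let $P\subseteq\cR_X$ be a subbundle of degree $x$.
\begin{enumerate}
\item[(i)] If $\rk P=1$, then $x\leq(8n-58)/9$. Moreover $x\leq(n-15)/2$ unless the span of $P$ has rank $3$.
\item[(ii)] If $\rk P=2$, then $x\leq n-19$. If moreover $x>(2n-52)/3$, then every subsheaf $\cU\subseteq\cE$ with $P\subseteq\pi^*\cU$ has rank $4$ and satisfies $15\deg\cU\geq12x-n+131$.
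\item[(iii)] No proper subsheaf $\cU\subseteq\cE$ satisfies $\cR_X\subseteq\pi^*\cU$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) The span $\cU\subseteq\cE\subseteq\pi_*K$ has rank $f\geq2$. We use Lemma~\ref{lem:line}. If $f=4$, then $4x+\tau_4\leq5(n-3)$, so $x\leq(n-15)/2$. If $f=3$, then $3x+\tau_3\leq5\deg\cU\leq6n-\tau_3$, so $x\leq(8n-58)/9$.

Let $f=2$, and let $D=K(-Z)$ be the sheaf generated by $\cU$. As in \eqref{eq:ranktwo}, we obtain a model of arithmetic genus $g+\delta'$. Let $\kappa$ be the length of $\Omega_{C/\PP(\cU)}$. A branch of multiplicity $m$ contributes $m-1$ to it, so $\kappa\leq\min(\delta',4e)$. Put $P'=\ker(\pi^*\cU\to D)$. The cokernel of the derivative $P'\to D\otimes\Omega_{C/\PP^1}$ has length $\kappa$. Hence the image of $P'$ in $K\otimes\Omega_{C/\PP^1}$ has length at least $4e-\kappa-\deg Z$. By \eqref{eq:conormal} and \eqref{eq:ranktwo},
\[ x\leq5\deg\cU-\deg D-4e+\kappa+\deg Z=2n-5e+\kappa-\frac{\delta'}2\leq2n-3e=\frac{n-15}2. \]

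(ii) The bundle of relative quadrics $\cF=\ker(\operatorname{Sym}^2\cE\to\pi_*K^2)$ has rank $5$ and degree at least $2n-10$. Generically on $\tC$, it consists of the symmetric $5\times5$ matrices with zero diagonal and zero row sums. The $a$-th conjugate of the gradient map $\pi^*\cF\to\cR_X\otimes K$ takes the $a$-th row. Its generic kernel $Q_a$ is the pencil of cones with vertex $p_a$.

We have $Q_a\cap Q_b=0$ for $a\neq b$, and the $Q_a$ together span $\cF$. Furthermore,
\begin{equation}\label{eq:cones}
\text{nonzero elements $q_a\in Q_a$ $(1\leq a\leq5)$ span a space of dimension at least $3$.}
\end{equation}
Otherwise $q_5$ would be a combination of $q_a$ and $q_b$ for all $a<b<5$, so each of its entries would vanish.

The line bundle $D=(\cR_X/P)\otimes K$ has degree $3n-25-x$. Let $\rho\geq1$ be the rank of $\cF\to\pi_*D$, let $\cF'$ be its kernel, and put $\phi=5\deg\cF'$. Lemma~\ref{lem:line}(i) gives
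\begin{equation}\label{eq:phi}
\phi\geq10n-50-\rho(3n-25-x)+\tau_\rho.
\end{equation}
The gradient maps $\pi^*\cF'$ to $P\otimes K$. We go through the values of $\rho$.
\begin{itemize}
\item $\rho=1$: Then $\cF'$ contains every $Q_a$, which is impossible.
\item $\rho=5$: Then $\phi=0$, and $x\leq-20$.
\item $\rho=4$: The gradient is nonzero on $\pi^*\cF'$, so $\phi-2n\leq(8n-58)/9$ by (i). Hence $x\leq(17n-643)/36$.
\item $\rho=3$: By \eqref{eq:cones} the gradient is injective on $\pi^*\cF'$, so $\phi\leq x+4n$. Hence $x\leq(2n-52)/3$.
\item $\rho=2$: The kernel $B$ of $\pi^*\cF'\to P\otimes K$ is a line bundle, since $Q_a\cap Q_b=0$. We have $\deg B\geq\phi-x-4n$. By \eqref{eq:cones} its span is $\cF'$, so $\phi\geq3\deg B+\tau_3$. Together with \eqref{eq:phi} this gives
\[ 2(4n+2x+\tau_2)\leq2\phi\leq3x+12n-\tau_3. \]
Thus $x\leq4n-2\tau_2-\tau_3=n-19$. We also obtain $\deg B\geq x+\tau_2$.
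\end{itemize}

Now let $x>(2n-52)/3$, so that $\rho=2$. We claim that the cones given by $B$ have rank $3$. If not, they are multiples of products $E_{ab}E_{ij}$. The orbit of such a product under a $5$-cycle in the Galois group would then span a nontrivial three-dimensional representation of $\mathbb Z/5$ over $\mathbb Q$. No such representation exists.

Suppose $P\subseteq\pi^*\cU$, and view a local section $q$ of $\cF'$ as a symmetric map $\cE^\vee\to\cE$. Its pullback sends $K^{-1}\subseteq\pi^*\cE^\vee$ into $\pi^*\cU$. By duality for $\pi$, the composite $(\pi_*K)^\vee\twoheadrightarrow\cE^\vee\to\cE$ lands in $\cU$, and hence so does $q$. We therefore have an injection
\[ B\otimes M^\vee\to M\cap\pi^*\cU. \]
It follows that $\rk\cU=4$ and
\[ \deg(M\cap\pi^*\cU)\geq3(x+\tau_2)-(3n-15)=3x-n+29. \]
Lemma~\ref{lem:line}(iii) gives the stated bound.

(iii) Otherwise there are a point $z\in\PP^1$ and a nonzero functional $\lambda$ on the fibre $\cE|_z$ such that the induced map $\cR\to\OO_C$ vanishes on the divisor $\pi^*z$. Let $p$ lie over $z$. We have $M(-\Ram)\subseteq\cR_X$, and $\Ram$ has smaller multiplicity at $p$ than $\pi^*z$. So $\lambda$ kills $M|_p$, that is, $\lambda$ is evaluation at $p$ up to a scalar. As $K$ is very ample, this forces $\pi^*z=5p$. But $h^0(\OO_C(3p))=1$, so near $p$ evaluation at $p$ maps $\cR$ onto $\OO_C(-2p)$. This is a contradiction.
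\end{proof}

In particular $\mu_{\max}(\cR_X)\leq(8n-58)/9$ and $\mu_{\min}(\cR_X)\geq-6$. It follows that every quotient bundle of $\cR_X^a$ has degree at least $-6$.

\subsection{Lifting subsheaves}\label{sec:lift}

For a subspace $U\subseteq V_1$, put $\cW_U=(V\otimes\OO)/(U\otimes\OO(-1))$. This is a globally generated bundle of degree $\dim U$ on $\PP^1$, and
\[ 0\to(V_1/U)\otimes\OO(-1)\to\cW_U\to\cE\to0 \]
is exact. Let $P\subseteq\cR_X$ be any subsheaf and put $\cH(P)=\pi_*(P\otimes\omega_\pi)$. By duality, the inclusion $P\to\pi^*\cE$ corresponds to a map $\cH(P)\to\cE$. We define
\[ U(P)=\operatorname{im}\bigl(H^0(\cH(P)(-1))\to H^0(\cE(-1))=V_1\bigr). \]
The obstruction to lifting $\cH(P)\to\cE$ to $\cW_U$ lies in
\[ \operatorname{Ext}^1\bigl(\cH(P),(V_1/U)\otimes\OO(-1)\bigr)=\operatorname{Hom}\bigl(H^0(\cH(P)(-1)),V_1/U\bigr), \]
and it is the natural map. Hence \emph{$P$ lifts to $\pi^*\cW_U$ if and only if $U(P)\subseteq U$.}

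For $P\neq0$ put
\[ y(P)=\deg P+6\rk P+5. \]
Proposition~\ref{prop:scroll} shows that $y(P)\leq n-2$.

\begin{proposition}\label{prop:lift}
Let $0\neq P\subseteq\cR_X$ be a subsheaf with $y=y(P)\geq0$, and let $u=\dim U(P)$. Then $y\leq u+c$ and $y<2u$.
\end{proposition}

\begin{proof}
Put $x=\deg P\geq-23$. Lift $P$ to $\pi^*\cW_{U(P)}$, and let $\cU$ be the span of the lift, of rank $f$. The core of the lift is zero. We have $\deg\cU\leq u$, and every subsheaf of $\cW_{U(P)}$ on $\tC$ has degree at most $5u$.

\emph{Step 1: bounds for arbitrary $P$.} We claim that
\begin{equation}\label{eq:general}
\begin{aligned}
5u&\geq2x+e&&\text{if }\rk P=1,\\
10u&\geq3x+\tau_3&&\text{if }\rk P=2,\\
5u&\geq\min\bigl(\tfrac43x+2e,\ 2x+5e-2n\bigr)&&\text{if }\rk P=3.
\end{aligned}
\end{equation}
In rank $1$ this follows from Lemma~\ref{lem:line}(ii), since $f\geq2$.

In rank $2$, either $f=3$ and Lemma~\ref{lem:line}(iii) applies, or two conjugates are independent. In the latter case Lemma~\ref{lem:collide} gives the stronger bound $5u\geq2x+2e$.

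In rank $3$, Lemma~\ref{lem:line}(iii) covers $f=4$. If $f\geq5$, we can number the conjugates so that $\rk S_2\geq5$. If $\rk S_2=6$, then $\deg S_2\geq2x+3e$, which suffices. If $\rk S_2=5$, the kernel of $P^2\to\cW_{U(P)}/S_1$ is a line subsheaf of $\cR_X^2$ on which $\ell_1=0$. Some other coordinate, say $\ell_3$, is nonzero on it. Its local sections lift to sections of $K$ on $C\times\tC$ that vanish on $\Gamma_1+2\Gamma_2$. It therefore maps nontrivially to $p_3^*K(-\Delta_{13}-2\Delta_{23})$ and has degree at most $2n-3e$. Lemma~\ref{lem:collide} gives $\deg S_2\geq2x+5e-2n$.

\emph{Step 2: the inequality $y\leq u+c$.} If $P$ has colength $\kappa$ in its saturation, then saturating raises $y$ by $\kappa$ and $u$ by at most $\kappa$. So we may assume that $P$ is a subbundle. We must show that $5(y-u)\leq(3n+65)/2$.
\begin{itemize}
\item $\rk P=1$: If $x\leq(n-15)/2$, then \eqref{eq:general} gives $5(y-u)\leq n+30$. Otherwise $f\geq3$ by Proposition~\ref{prop:scroll}(i). Then $5u\geq3x+3e$, and $x\leq n$ gives $5(y-u)\leq(n+95)/2$.

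\item $\rk P=2$: If $x\leq(2n-52)/3$, then \eqref{eq:general} gives $5(y-u)\leq(3n+39)/2$. Otherwise Proposition~\ref{prop:scroll}(ii) applies to the image of $\cU$ in $\cE$, so $f\geq4$; recall also that $x\leq n-19$. If $f=4$, then $\cU$ injects into $\cE$. Hence $15u\geq12x-n+131$ and $5(y-u)\leq(4n+67)/3$. If $f\geq5$, choose two independent conjugates and a third that is not contained in $S_2$. Lemma~\ref{lem:collide} gives
\[ 5u\geq(2x+2e)+\Bigl(x-\frac{8n-58}9+2e\Bigr), \]
so $5(y-u)\leq37+(8n-58)/9$.

\item $P=\cR_X$: We need $5u\geq(7n-85)/2$. By Proposition~\ref{prop:scroll}(iii), the map $\cU\to\cE$ is onto. If $f=4$, then $u\geq n-3$.

Let $f=5$. Each $E_{ij}$ has three lifts to $\cU$, one in each $P^a$ with $a\neq i,j$. If the three always agreed, the lifts would satisfy the relations $E_{ij}+E_{jk}=E_{ik}$ and would span a space of dimension $4$. So two of them differ. By \eqref{eq:Eij}, their difference is a nonzero map
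\[ \OO(-2)\otimes\OO_{\tC}(\Delta_{ij}-\Delta_{ai}-\Delta_{aj}-\Delta_{bi}-\Delta_{bj})\to\ker(\cU\to\cE). \]
Hence $5u\geq5(n-3)-10-3e=(7n-65)/2$.

Let $f\geq6$, with $S_2$ as in Step 1. If $\rk S_2=6$, then $5u\geq2x+3e=(7n-85)/2$. If $\rk S_2=5$, a third conjugate adds at least $2e-6$ to the degree, and $5u\geq(7n-77)/2$.
\end{itemize}

\emph{Step 3: the inequality $y<2u$.} For $y>2c$ this follows from Step 2. Let $y\leq2c=(3n+65)/5$. The four bounds in \eqref{eq:general} show that $10u-5y$ is at least one of
\[ n-39-y,\qquad\frac{5n-124}3-2y,\qquad\frac{6n-154-7y}3,\qquad n-67-y. \]
All four are positive, because $n>200$.
\end{proof}

\subsection{Subbundles of the kernel bundle}\label{sec:kernel}

Let $G\subseteq M_L$ be a subbundle of rank $r$ and degree $-d$, and put $\eps=d-r$. Evaluation at $r$ general points $z_i$ embeds $G$ in $\bigoplus\OO_C(-z_i)$, so $\eps\geq0$. Let $U\subseteq V_1$ be the smallest subspace with $G\subseteq U\otimes\OO_C$, and put $u=\dim U$.

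\begin{proposition}\label{prop:kernel}
Assume that $\eps\leq n-2$, $\eps\leq u+c$ and $\eps<2u$. Put $t=n-1-\eps$. Then there are an integer $\gamma\geq0$ and an effective divisor $T$ on $\PP^1$ such that
\[ 14\gamma+3t\leq c-2,\qquad\deg T\geq t+4\gamma, \]
and such that the sections vanishing on $\pi^*T$ have codimension at most $2\gamma$ in $U$.
\end{proposition}

\begin{proof}
Let $\cG^-\subseteq\cG^+\subseteq V_1\otimes\OO$ be the core and the span of $G$, of degrees $-\gamma^-$ and $-\gamma$. Since $H^0(M_L)=0$, the core has no trivial summand. Splitting both bundles into line bundles, we find
\begin{equation}\label{eq:split}
\gamma^-\geq\rk\cG^-,\qquad u\leq\rk\cG^++\gamma,\qquad h^0(\cG^+)\geq\rk\cG^+-\gamma.
\end{equation}
We distinguish cases according to the position of the conjugates.

\emph{Case 1: all conjugates coincide.} Then $d=5\gamma$ and $\gamma\geq r$. So $\eps=5\gamma-r\geq2(r+\gamma)\geq2u$, contrary to the assumption.

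\emph{Case 2: two conjugates meet in codimension at least $2$.} Choose $G^1,G^2$ so that this codimension $w_2$ is maximal. Number further conjugates so that the intersections $I_l=G^1\cap\dots\cap G^l$ decrease strictly until $I_k=\cG^-$. Put $w_l=\rk(I_{l-1}/I_l)$ and $\gamma_2=-\deg S_2$.

The quotient $(V_1\otimes\OO)/G^l$ is globally generated of degree $d$, so its subsheaves have degree at most $d$. By Lemma~\ref{lem:collide}, $\deg(I_{l-1}/I_l)\leq d-(l-1)ew_l$. For $l=2$ we may subtract $\gamma_2$ from this bound, because the image lies in $S_2/G^2$. Summing and using \eqref{eq:split}, we get
\begin{equation}\label{eq:chain}
k\eps\geq(5-k)r+\gamma_2+\sum_{l=2}^kw_l\bigl((l-1)e-5\bigr).
\end{equation}
Three translates of $S_2$ under a $5$-cycle span $\cG^+$. Subsheaves of a trivial bundle have nonpositive degree, so the degree of a sum is at least the sum of the degrees. Thus $5\gamma\leq3\gamma_2$. Also $\rk\cG^+\leq r+4w_2$, and therefore $r+\frac35\gamma_2\geq u-4w_2$.

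It follows that $(5-k)r+\gamma_2\geq\min(5-k,\frac53)(u-4w_2)$. Insert this in \eqref{eq:chain}, and use $w_2\geq2$, $w_l\geq1$ and $u\geq\eps-c$:
\[
\begin{array}{lll}
k=2:&6\eps\geq5u+3n-55,&\text{so }\ \eps\geq(3n-175)/2;\\
k=3:&9\eps\geq5u+6n-55,&\text{so }\ \eps\geq(9n-175)/8;\\
k=4:&8\eps\geq2u+7n-21,&\text{so }\ \eps\geq(16n-85)/15;\\
k=5:&10\eps\geq11n+5.&
\end{array}
\]
Each line contradicts $\eps\leq n-2$.

\emph{Case 3: $\rk\cG^-=r-1$ and $f=\rk(\cG^+/\cG^-)\geq3$.} Lemma~\ref{lem:line}(ii), applied to $G/\pi^*\cG^-$, gives $fd\geq5(f-1)\gamma^-+5\gamma+\tau_f$. By \eqref{eq:split},
\[ \eps\geq(r-1)+\gamma-1+\tau_f/f\geq u-f-1+(f-1)e/2\geq u+e-4>u+c, \]
a contradiction.

\emph{Case 4: $\rk\cG^+=r+1$.} This is the only remaining possibility. The line bundle $D=\pi^*\cG^+/G$ has degree $d-5\gamma$. The subsheaf $\cG^+/\cG^-\subseteq\pi_*D$ has some rank $f\geq2$ and degree at least $r+1-f-\gamma$. Lemma~\ref{lem:line}(i) yields
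\begin{equation}\label{eq:corank}
f\eps\geq(5-f)(r+1)+5(f-1)\gamma-4f+\tau_f\geq(5-f)u+(6f-10)\gamma-4f+\tau_f.
\end{equation}
For $f=2$, together with $2u>\eps$, this gives $\eps>4(n-5)/3$. For $f=3$, together with $u\geq\eps-c$, it gives $\eps\geq(16n-230)/15$. For $f=5$ it gives $\eps\geq n+1$. As $n>200$, each of these contradicts $\eps\leq n-2$.

So $f=4$, and \eqref{eq:corank} reads
\begin{equation}\label{eq:four}
4\eps\geq u+14\gamma+3n-1.
\end{equation}
With $u\geq\eps-c$ this becomes $14\gamma+3t\leq c-2$.

Evaluation $\pi^*\cG^+\to L$ induces a map $D\to L$. If this map were zero, then $H^0(\cG^+)=0$, and so $u\leq2\gamma$ by \eqref{eq:split}. Then \eqref{eq:four} would give $\eps>2u$. So the map is nonzero.

The trace $\pi_*D\to\pi_*L\to\OO(-3)$ therefore has image $\OO(-3)(-T)$ for an effective divisor $T$. By duality, $D\to L$ vanishes on $\pi^*T$. The kernel of this trace has rank $4$. It contains $\cG^+/\cG^-$, because $V_1\otimes\OO$ has no nonzero map to $\OO(-3)$. Comparing degrees,
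\[ r-3-\gamma\leq d-5\gamma-2e+3+\deg T, \]
that is, $\deg T\geq t+4\gamma$. Finally, the sections in $H^0(\cG^+)\subseteq U$ vanish on $\pi^*T$, and by \eqref{eq:split} they have codimension at most $2\gamma$.
\end{proof}

\subsection{Stability of the normal bundle}\label{sec:stable}

\begin{theorem}\label{thm:stable}
A pentagonal canonical curve with $g\geq202$ and $3\delta(C)>g+10$ has stable normal bundle.
\end{theorem}

\begin{proof}
Suppose that $F\subseteq\cR$ is a nonzero proper subbundle with $\mu(F)\geq-6n/(n-1)$. Sequence \eqref{eq:fund} induces
\[ 0\to G\otimes A^{-1}\to F\to P\to0, \]
with $G\subseteq M_L$ a subbundle and $P\subseteq\cR_X$ a subsheaf. In the notation of Section~\ref{sec:kernel}, the slope condition says
\begin{equation}\label{eq:destab}
\eps-\deg P-6\rk P\leq\frac{6\rk F}{n-1}<6.
\end{equation}

If $P=0$, then $\eps\leq5$ and $\eps<r\leq u$. Proposition~\ref{prop:kernel} applies and gives $3(n-6)\leq c-2$, which is false.

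So $P\neq0$, and \eqref{eq:destab} means $0\leq\eps\leq y(P)\leq n-2$. The inclusion $F\subseteq V\otimes\OO_C$ lifts $P$ to $\pi^*\cW_U$, so $U(P)\subseteq U$. By Proposition~\ref{prop:lift}, the hypotheses of Proposition~\ref{prop:kernel} hold. Let $t$, $\gamma$ and $T$ be as there. We will show that $\pi^*T$ imposes more than $2\gamma$ conditions on $U(P)$.

Let $P_0\subseteq P$ be the first step of the Harder--Narasimhan filtration. We have $\deg P\geq\eps-23=n-24-t$. From $14\gamma+3t\leq(3n+45)/10$ we get
\[ \mu(P_0)\geq\frac{n-24-t}3>\frac{3n+45-30t}{14}\geq10\gamma. \]
Since $P_0$ is semistable, it follows that
\begin{equation}\label{eq:vanish}
H^1(P_0\otimes K\otimes A^{-2\gamma})=0.
\end{equation}

Let $T_0$ be the largest effective divisor on $\PP^1$ on which $\cH(P_0)\to\cE$ vanishes. Then $P_0(\pi^*T_0)\subseteq M$. By \eqref{eq:conormal} we have $P_0(Z)\subseteq\cR_X$, where $Z$ is the positive part of $\pi^*T_0-\Ram$. On each fibre $\Ram$ has degree at most $4$, so $\deg Z\geq\deg T_0$. As $P_0$ is saturated in $P$, the colength of $P$ in its saturation $\overline P$ is at least $\deg Z$. Hence
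\[ \deg T_0\leq y(\overline P)-y(P)\leq n-2-\eps=t-1. \]
The positive part of $T-T_0$ therefore contains an effective divisor $T'$ of degree $2\gamma+1$.

By \eqref{eq:vanish}, $H^0(\cH(P_0)(-1))$ surjects onto $\cH(P_0)(-1)|_{T'}$. The map $\cH(P_0)\to\cE(-T_0)$ vanishes nowhere, so the composite
\[ H^0(\cH(P_0)(-1))\to\cE(-1)(-T_0)|_{T'} \]
has rank at least $2\gamma+1$. On the other hand, it kills every section whose image in $U$ vanishes on $\pi^*T$. By Proposition~\ref{prop:kernel} its rank is at most $2\gamma$. This contradiction completes the proof.
\end{proof}

\section{Instability of the normal bundle for curves of small defect}\label{sec:small}

For these curves the destabilizing subbundle comes from a rational surface. The del Pezzo surface plays the same role in genus $6$; see \cite[Appendix~A]{Bruns} and \cite[Remark~1]{CLV22}.

\begin{proposition}\label{prop:small}
Let $C$ be a pentagonal canonical curve with $3\delta(C)\leq g+10$. Then $\cN_C$ has a line subbundle of degree at least $2g+5$. In particular, $\cN_C$ is not semistable if $g\geq9$.
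\end{proposition}

\begin{proof}
Choose a model with $p_a(C')=g+\delta$, where $\delta=\delta(C)$. Blow up singular points, of multiplicities $m_i\geq2$, until the strict transform is smooth. We obtain a rational surface $Y\supseteq C$. Since $\sum m_i\leq\sum m_i(m_i-1)=2\delta$, formula \eqref{eq:model} gives
\[ -K_Y\cdot C\geq\tfrac12(g+24-3\delta)\geq7. \]
Thus $\deg\cN_{C/Y}\geq2g+5$.

As $Y$ is rational, $H^0(K_Y+C)\to H^0(\omega_C)$ is an isomorphism. So the canonical embedding extends to a neighbourhood of $C$ in $Y$. A general fibre of the ruling has degree $3$ with respect to $K_Y+C$, and it meets $C$ in five points that span a $\PP^3$. It is therefore embedded as a twisted cubic in this $\PP^3$. The tangent lines of $C$ at the five points do not lie in the $\PP^3$, since these points are not base points of the series residual to the pencil. Hence $\cN_{C/Y}\to\cN_C$ is nonzero. Finally, $2g+5>\mu(\cN_C)$ for $g\geq9$.
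\end{proof}

Theorem~\ref{thm:stable} and Proposition~\ref{prop:small} together prove Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Curves of type $(5,m)$ on $\PP^1\times\PP^1$ with at most three nodes realize every genus in our range. They are pentagonal by the Castelnuovo--Severi inequality. So the locus is nonempty.

A family of integral curves $C'$ of geometric genus $g$ on a smooth surface $Y$, with $-K_Y\cdot C'>0$, has dimension at most $-K_Y\cdot C'+g-1$; see \cite[Section~3.B]{HM}. The automorphism group of a Hirzebruch surface has dimension at least $6$ and acts on models with finite stabilizers. By \eqref{eq:model}, the curves of defect $\delta\leq(g+10)/3$ thus depend on at most
\[ \tfrac12(3g+\delta+10)\leq\tfrac13(5g+20) \]
moduli. The pentagonal locus has dimension $2g+5$, which gives the bound on the codimension.

For $k\geq5$, the locus of curves of gonality at most $k$ is irreducible and contains the pentagonal curves. Since stability is an open condition, the last claim follows.
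\end{proof}

\begin{remark}\label{rem:low}
A model on $\mathbb F_s$ that meets the minimal section in degree $m\geq0$ has arithmetic genus $10s+4m-4$. If this is at most $14$, then either $s=0$ and $m\leq4$, which is impossible for a pentagonal curve, or $s=1$ and the model comes from a plane curve of degree at most $7$.

For $g=7$, the inequality $3\delta\leq g+10$ means $p_a\leq12$. It would force a singular plane sextic, which has gonality at most $4$. So it holds for no pentagonal curve, in agreement with \cite{AFO}.

For $g=8$ it means $p_a\leq14$, and it forces a plane septic. Conversely, a $\mathfrak g^2_7$ on a pentagonal curve of genus $8$ gives a septic with only double points, and blowing up one of them gives a model with $p_a=14$. So in genus $8$ our criterion is that of \cite{Bruns}. In this genus $2g+5=\mu(\cN_C)$, which is why the exceptional curves found there can still have semistable normal bundle.
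\end{remark}

\end{document}
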